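\documentclass[11pt]{article}

\usepackage{amsmath,amssymb}

\def\C{{\mathbb C}}
\def\E{{\mathbb E}}
\def\N{{\mathbb N}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\T{{\mathbb T}}
\def\Z{{\mathbb Z}}
\def\cB{{\cal B}}
\def\cL{{\cal L}}

\def\Ad{{\rm Ad}\,}
\def\dist{{\rm dist}}
\def\Mat{{\rm Mat}}
\def\SL{{\rm SL}}
\def\Tr{{\rm Tr}\,}

\def\eps{\varepsilon}
\def\eop{\mbox{\ }\hfill\rule{2mm}{2mm}\medskip}

\title{\bf On the Lebesgue component of semiclassical measures of quantized
Arnold cat maps}
\author{Claude}
\date{Autonomous unpublished manuscript}



\begin{document}

\maketitle

\begin{abstract}
We determine for which sequences of Planck constants $1/N$ every semiclassical
measure of a quantized cat map of the two-torus has a Lebesgue component. The
condition is arithmetic, and when it holds the component has weight at least
$1/2$. It holds whenever the quantum period grows faster than every power of
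$\log N$. Neither this rate nor the constant $1/2$ can be improved.
\end{abstract}

\bigskip

\section{Introduction}
Semiclassical measures describe the limiting distribution of eigenfunctions of
a quantized dynamical system. For a cat map $T$ quantized on $\C^N$ they depend
on the arithmetic of $N$, in particular on the order $P(N)$ of $T$ modulo $N$.
Kurlberg and Rudnick \cite{KR} proved that the Lebesgue measure $m$ is the only
limit along a set of integers of density one, and Bourgain \cite{Bo} proved the
same along primes with $P(N)>N^\eps$. On the other hand, Faure, Nonnenmacher
and De~Bi\`evre \cite{FND} used periods of order $\log N$ to obtain the limits
${1\over2}(m+\nu)$ with $\nu$ carried by a periodic orbit (see \cite{Ko} for
recent work on such periods). For an arbitrary sequence, a semiclassical
measure has at least half of the maximal entropy \cite{Br,Ri} and full support
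\cite{Sc,DJ}, and its atomic part is no heavier than its Lebesgue part
\cite{FN}. These results do not say whether there is a Lebesgue part at all.
Faure and Nonnenmacher raised this question in \cite[Section 5.1]{FN}, as a
part of the problem of finding all semiclassical measures. For Anosov geodesic
flows a Liouville component is conjectured in \cite[Section 4.1]{D}, while the
Walsh-quantized baker's map has singular limits \cite{AN}.

We answer the question for every sequence of integers $N$. Our starting point
is Neshveyev's proof \cite{N} of the K-property of cat maps on certain
irrational rotation algebras. There Voiculescu's completely positive mappings
\cite{V} are applied to sums of images of a finite set under powers of $T$, and
the result is controlled, uniformly in the number of summands, because the
commutation phases are summable along orbits, as was found by Narnhofer
\cite{Nar}. We show that the same mappings give singular semiclassical measures
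when the phases split into boundedly many periodic sequences, each uniformly
summable over its period. The main point is the converse: a Lebesgue weight
smaller than $1/2$ forces such a splitting. As a consequence we find exactly
which measures occur when $P(N)$ grows faster than all powers of $\log N$. We
do not describe the whole set of limits along the sequences for which the
splitting exists.

\bigskip

\section{The Lebesgue component of semiclassical measures}
Fix $T\in\SL_2(\Z)$ with eigenvalues $\lambda,\lambda^{-1}$, $|\lambda|>1$.
Write $e(x)=e^{2\pi ix}$ and $\sigma(g,h)=g_1h_2-g_2h_1$. A {\it quantization}
of $T$ of level $N$ consists of an irreducible family of unitaries $u_g$,
$g\in\Z^2$, on $\C^N$ and a unitary $U$ such that
$$
u_gu_h=e\Bigl({\sigma(g,h)\over2N}\Bigr)u_{g+h},\qquad Uu_gU^*=u_{Tg}.
$$
The operator $u_g$ is scalar for $g\in N\Z^2$ and has trace zero otherwise.
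Quantizations exist for all $N$, and for even $N$ there is one with $u_g=1$ on
$N\Z^2$ \cite{HB,BD}.

Consider a sequence of quantizations of levels $N_j\to\infty$. Set
$\chi_g(x)=e(\sigma(g,x))$ for $x\in\T^2=\R^2/\Z^2$. States $\phi_j$ on
$\Mat_{N_j}(\C)$ {\it converge} to a probability measure $\mu$ on $\T^2$ if
$\phi_j(u_g)\to\int\chi_g\,d\mu$ for all $g$. By Bochner's theorem, any sequence
of states has a convergent subsequence. A {\it semiclassical measure} is a
limit, along a subsequence, of states defined by eigenvectors of $U$. These
measures form a closed set and are $T$-invariant. Since $m$ is ergodic, any
invariant probability measure is of the form $\mu=\beta(\mu)m+\mu_s$, where
$\beta(\mu)\in[0,1]$ and $\mu_s\perp m$.

\medskip\noindent
{\bf Theorem 1.} {\it
{\rm(i)} Suppose that $\log P(N_j)/\log\log N_j\to\infty$, or that the $N_j$
are primes and $P(N_j)/\log N_j\to\infty$. Then every semiclassical measure is
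of the form ${1\over2}(m+\nu)$, where $\nu$ is a $T$-invariant probability
measure.

{\rm(ii)} For every $r\in\N$ there exists a sequence of quantizations with
$P(N_j)\ge(\log N_j)^r$ which has a semiclassical measure singular with respect
to $m$.

{\rm(iii)} There exists a sequence of quantizations with
$P(N_j)\ge\exp((\log N_j)^{1/7})$ for which ${1\over2}(m+\nu)$ is a
semiclassical measure for every $T$-invariant probability measure $\nu$.}

\medskip
Parts (i) and (ii) come from the following criterion. By an {\it elementary
fraction} we mean a number $\pm\lambda^a/(\lambda^b-1)$ with $a,b\in\Z$,
$b\ge1$.

\medskip\noindent
{\bf Theorem 2.} {\it For any sequence of quantizations of levels
$N_j\to\infty$ the following conditions are equivalent:

{\rm(a)} some semiclassical measure $\mu$ has $\beta(\mu)=0$;

{\rm(b)} some semiclassical measure $\mu$ has $\beta(\mu)<1/2$;

{\rm(c)} there exist $q,r\in\N$ such that, for infinitely many $j$, the number
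$q/N_j$ is a sum of at most $r$ elementary fractions.}

\medskip
Let us first translate (c) into a statement on commutation phases. Set
$\delta=\lambda-\lambda^{-1}$ and $\ell_t=(\lambda^t-\lambda^{-t})/\delta$,
$t\in\Z$. These numbers are integers, and
\begin{equation} \label{e1}
\ell_{t+1}+\ell_{t-1}=(\Tr T)\ell_t,\qquad T^t=\ell_tT-\ell_{t-1}I.
\end{equation}
For $b\in\N$, set $\kappa_b(t)=\delta^{-1}\sum_{n\in t+b\Z}\lambda^{-|n|}$.
With a constant $C$ depending only on $T$, we have
\begin{equation} \label{e2}
|\kappa_b(t)|\le C|\lambda|^{-\dist(t,b\Z)},\qquad
\sum^{b-1}_{t=0}|\kappa_b(t)|\le C.
\end{equation}
For $z\in\Q(\lambda)$ with Galois conjugate $z'$, put
$[z]_t=(z\lambda^t-z'\lambda^{-t})/\delta$. Then $[\lambda^az]_t=[z]_{t+a}$, and
$$
\Bigl[{1\over\lambda^b-1}\Bigr]_t
 ={1\over\delta}\Bigl(\sum_{k\ge1}\lambda^{t-kb}+\sum_{k\ge0}\lambda^{-t-kb}\Bigr)
 \equiv\kappa_b(t)\ \ {\rm mod}\ \Z,
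$$
because replacing $\lambda^n$ by $\lambda^{-n}$ changes the middle expression
by the integer $\ell_n$. This is a periodic form of the estimate used in
\cite{Nar,N}. It shows that $\kappa_b$ satisfies the recurrence in (\ref{e1})
modulo $\Z$, and that $D_b\kappa_b(t)\in\Z$, where
$D_b=|(\lambda^b-1)(\lambda^{-b}-1)|=|\det(T^b-I)|$. It shows also that if
$q/N=\sum^r_{i=1}\eps_i\lambda^{a_i}/(\lambda^{b_i}-1)$, $\eps_i=\pm1$, then
\begin{equation} \label{e3}
{q\ell_t\over N}\equiv\sum^r_{i=1}\eps_i\kappa_{b_i}(t+a_i)\ \ {\rm mod}\ \Z
\ \ \ \forall t\in\Z.
\end{equation}

To deduce Theorem 1(i) from Theorem 2, it suffices to check that, for fixed $q$
and $r$ and large $N$, the congruence (\ref{e3}) implies $P(N)=O((\log N)^r)$,
and $P(N)=O(\log N)$ if $N$ is prime. Let $b_1\le\ldots\le b_r$. Take a large
constant $C_0$, and let $k\ge0$ be the least index such that $k=r$ or
$$
b_{k+1}>C_0(\log N+b_1+\ldots+b_k).
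$$
Then $b_1,\ldots,b_k=O(\log N)$. Suppose $k<r$. The sum $\Sigma(t)$ of the
terms with $i>k$ in (\ref{e3}) belongs to $D^{-1}\Z$, where
$D=ND_{b_1}\ldots D_{b_k}$, and $\log D=O(\log N+b_1+\ldots+b_k)$. Counting
densities, we find $t$ at distance at least $b_{k+1}/4r$ from all the
progressions $-a_i+b_i\Z$, $i>k$. If $C_0$ is large enough, (\ref{e2}) gives
$|\Sigma(t)|,|\Sigma(t+1)|<1/D$. So these two numbers vanish, and by the
recurrence $\Sigma$ takes integral values only. Thus the terms with $i>k$ can
be omitted from (\ref{e3}).

Consequently $q\ell_t$ has period $b=b_1\ldots b_k$ modulo $N$, so
$q(T^b-I)\equiv0$ mod $N$. The matrices $M\in\SL_2(\Z/N\Z)$ with $q(M-I)=0$
form a group of order at most $q^4$, whence $P(N)\le q^4b=O((\log N)^r)$.
Taking $t=1$ in (\ref{e3}), we see also that $N$ divides
$qD_{b_1}\ldots D_{b_k}$. If $N$ is a large prime, it divides some $D_{b_i}$,
$i\le k$. Then $T^{b_i}$ is both unipotent and semisimple modulo $N$, and
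$P(N)\le b_i=O(\log N)$.

To deduce Theorem 1(ii), note that for all sufficiently large $a\in\N$
\begin{equation} \label{e4}
\ell_a\,|\,2N\ \Rightarrow\ a\,|\,P(N).
\end{equation}
Indeed, by (\ref{e1}), $N$ divides $T_{12}\ell_{P(N)}$, and $T_{12}\ne0$. By
the classical identity $\gcd(\ell_a,\ell_b)=|\ell_{\gcd(a,b)}|$, the number
$\ell_a$ then divides $2T_{12}\ell_{\gcd(a,P(N))}$. For large $a$ this is
impossible if $\gcd(a,P(N))\le a/2$. Now take
$N_j=|\ell_j\ell_{j+1}\ldots\ell_{j+r}|$. Then $\log N_j=O(j)$, while by
(\ref{e4}), for large $j$, we have
$P(N_j)\ge{\rm lcm}(j,\ldots,j+r)\ge cj^{r+1}$ with $c>0$ depending on $r$.
Expanding into partial fractions in the variable $x=\lambda^j$, we get
$$
\pm{1\over N_j}=\prod^r_{i=0}{\delta\lambda^ix\over\lambda^{2i}x^2-1}
 =\sum^r_{i=0}{\alpha_i+\alpha'_i\lambda^j\over\lambda^{2(i+j)}-1},
$$
where $\alpha_i,\alpha'_i\in\Q(\lambda)$ do not depend on $j$. So (c) holds
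with any $q$ such that $q\alpha_i,q\alpha'_i\in\Z+\Z\lambda$.

Theorem 1(iii) will be proved in Section 3.

\medskip
We turn to Theorem 2. The implication (a)$\Rightarrow$(b) is trivial. To prove
(b)$\Rightarrow$(c), we pass to a subsequence and assume that $\Ad U$-invariant
states $\phi_j$ converge to $\mu$, $\beta(\mu)<1/2$. The idea that the
commutation relations along an orbit restrict the invariant states goes back to
Narnhofer and Thirring \cite{NT}.

Let $B(\Z)$ be the algebra of sequences $t\mapsto\int z^t\,d\nu(z)$, where
$\nu$ is a complex measure on the unit circle, normed by the total variation of
$\nu$. Let $\cB$ be the unital commutative Banach algebra of functions $F(j,t)$
with
$$
||F||=\sup_j||F(j,\cdot)||_{B(\Z)}<\infty.
$$
The shift $(SF)(j,t)=F(j,t+1)$ is an isometric automorphism of $\cB$. Let $\cL$
be the group of integral sequences satisfying the recurrence in (\ref{e1}).
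Writing $s_t=s^+\lambda^t+s^-\lambda^{-t}$, we identify $\cL$ with a lattice in
the $(s^+,s^-)$-plane, on which the shift acts by
$(Ss)^\pm=\lambda^{\pm1}s^\pm$. For $s\in\cL$, set $\omega_s(j,t)=e(s_t/N_j)$.

\medskip\noindent
{\bf Lemma 1.} {\it There exists $q\in\N$ such that $\omega_{qs}\in\cB$ for all
$s\in\cL$.}

\medskip\noindent{\it Proof.}
Choose coordinates $g^+,g^-$ in an eigenbasis of $T$ so that the sequence
$s^{gh}_t=\sigma(g,T^th)$ is given by
$$
s^{gh}_t=g^-h^+\lambda^t-g^+h^-\lambda^{-t}.
$$
Both coordinates of a non-zero integral vector are non-zero.

We begin with an argument of Helson and Lowdenslager \cite{HL}. Let $H$ be the
closed span of $\{\chi_g:g^+>0\}$ in $L^2(\mu)$, and $k$ the projection of $1$
onto $H^\perp$. If $g^+>0$, then $\chi_gk\in H$, so $\int\chi_g|k|^2d\mu=0$. By
conjugation this holds for all $g\ne0$. Hence $|k|^2\mu$ is a multiple of $m$,
and $k=0$ almost everywhere for $\mu_s$. Therefore
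$||k||_2^2=\int k\,d\mu\le||k||_2\,\beta(\mu)^{1/2}$, so $||k||^2_2<1/2$. Thus
there is a trigonometric polynomial $f$ with frequencies in $\{g^+>0\}$ such
that, for $z=\int f\,d\mu$,
$$
|1-z|^2+||f-z||^2_2=||1-f||^2_2<1/2\le|1-z|^2+|z|^2.
$$
Dividing $f$ by $z$, and doing the same for the other coordinate, we obtain
trigonometric polynomials
$$
f_\pm=\sum_{g^\pm>0}c^\pm_g\chi_g,\qquad\int f_\pm\,d\mu=1,\qquad
||f_\pm-1||_2<1.
$$

For any matrices $x$ and $y$, the sequence $t\mapsto\phi_j(xU^tyU^{-t})$ is a
matrix coefficient of a unitary in the GNS-space of $\phi_j$, so its norm in
$B(\Z)$ is at most $\phi_j(xx^*)^{1/2}\phi_j(y^*y)^{1/2}$. A similar bound
holds for the opposite order of the factors. In particular, the functions
$$
F_{gh}(j,t)=\phi_j(u_gu_{T^th}),\qquad F'_{gh}(j,t)=\phi_j(u_{T^th}u_g)
$$
belong to $\cB$. They are related by
\begin{equation} \label{e5}
F_{gh}=\omega_{s^{gh}}F'_{gh}.
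\end{equation}
Set $G=\sum c^-_gc^+_hF_{gh}$. Applying the bound to $x=\sum c^-_gu_g-1$ and
$y=\sum c^+_hu_h-1$, and using $\phi_j(x),\phi_j(y)\to0$, we get
$$
\limsup_j||G(j,\cdot)-1||_{B(\Z)}\le||f_--1||_2\,||f_+-1||_2<1.
$$
Periodic sequences belong to $B(\Z)$, so we may discard finitely many $j$ and
assume that $G$ is invertible in $\cB$. The same applies to
$G'=\sum c^-_gc^+_hF'_{gh}$, and to the two sums obtained by interchanging
$c^+$ and $c^-$.

For a character $\gamma$ of $\cB$, let $\cL_\gamma$ be the set of $s\in\cL$ for
which there exists $F\in\cB$ with $\gamma(F)\ne0$ and $\omega_sF\in\cB$. This
is a semigroup. Fix a large even $n$, depending only on $T$ and $f_\pm$. Since
$\gamma(S^nG')\ne0$, we have $\gamma(S^nF'_{gh})\ne0$ for some pair with
$c^-_gc^+_h\ne0$. By (\ref{e5}), $S^ns^{gh}\in\cL_\gamma$. As $g^-h^+>0$ and
$n$ is large, this vector makes an angle less than $\pi/4$ with $(1,0)$. Using
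$G$ in place of $G'$, we find in $\cL_\gamma$ a vector of the form
$-S^ns^{gh}$, which makes such an angle with $(-1,0)$. The other two sums, with
$S^{-n}$ in place of $S^n$, do the same for $(0,-1)$ and $(0,1)$.

The convex cone spanned by these four lattice vectors is the whole plane. Hence
they satisfy a linear relation with positive integral coefficients, and the
semigroup they generate is a subgroup of finite index in $\cL$. The vectors
belong to a finite set independent of $\gamma$, so there exists $q$ such that
$q\cL\subset\cL_\gamma$ for all $\gamma$. For $s\in\cL$, the ideal
$\{F\in\cB:\omega_{qs}F\in\cB\}$ is then contained in no maximal ideal. So it
contains $1$.
\eop

\noindent
{\bf Lemma 2.} {\it The spectrum of $\omega_{q\ell}$ in $\cB$ is a proper
subset of the unit circle.}

\medskip\noindent{\it Proof.}
A character $\gamma$ of $\cB$ defines a homomorphism
$y_\gamma\colon\cL\to\C^*$, $y_\gamma(s)=\gamma(\omega_{qs})$. The function
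$\log|y_\gamma|$ is linear in $(s^+,s^-)$ and bounded above on
$\{\pm S^n\ell:n\in\Z\}$, so it is zero. Thus the $y_\gamma$ form a compact
subset $Y$ of the torus $\hat\cL$, invariant under the hyperbolic automorphism
dual to $S$.

For $F\in\cB$ and any finite sum we have
$||\sum c_nS^nF||\le||F||\max_{|z|=1}|\sum c_nz^n|$. Hence, for $y\in Y$ and
$s\in\cL$, there is a complex measure $\nu$ on the circle with
$y(S^ns)=\int z^nd\nu(z)$. By Wiener's lemma,
$$
\lim_{L\to\infty}{1\over L}\sum^{L-1}_{n=0}y(S^{n+k}s)\overline{y(S^ns)}
 =\sum_z|\nu(\{z\})|^2z^k.
$$
Take for $y$ a generic point of an ergodic measure on $Y$. We see that all the
characters of $\hat\cL$ have atomic spectral measures. So every ergodic measure
on $Y$ has discrete spectrum, and hence zero entropy. By the variational
principle, the topological entropy of $Y$ is zero.

Two points of the torus whose orbits stay sufficiently close during the time
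$[-n,n]$ are at distance $O(|\lambda|^{-n})$. So $Y$ can be covered by
$e^{o(n)}$ sets of diameter $O(|\lambda|^{-n})$. Therefore the set
$\{y(\ell):y\in Y\}$, which is the spectrum in question, has length zero.
\eop

By Lemma 2, some branch of the logarithm is holomorphic near the spectrum of
$\omega_{q\ell}$. Set $x=(2\pi i)^{-1}\log\omega_{q\ell}\in\cB$. Evaluations
are characters of $\cB$, so the sequence $x_t=x(j,t)$ is periodic, and
$x_t\equiv q\ell_t/N_j$ mod $\Z$. Then
$$
d_t=x_{t+1}-(\Tr T)x_t+x_{t-1}
$$
defines an element $d\in\cB$ which is periodic in $t$ for each $j$ and takes
finitely many values, all integral. The indicators of its level sets are
polynomials in $d$, so they also belong to $\cB$.

The norm of a periodic sequence in $B(\Z)$ is the sum of the moduli of its
Fourier coefficients. We can therefore use the quantitative idempotent theorem
of Green and Sanders \cite{GS}: if a function on a finite abelian group takes
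only the values $0$ and $1$, and this sum is at most $M$, then the function is
a sum, with signs, of at most $\exp\exp(O(M^4))$ indicators of cosets of
subgroups. It follows that $(d_t)_t$ is a sum, with signs, of indicators of
progressions $a+b\Z$, $1\le a\le b$, whose number is bounded independently of
$j$.

Since $d_t=(x_{t+1}-\lambda^{-1}x_t)-\lambda(x_t-\lambda^{-1}x_{t-1})$, we have
$$
x_1-\lambda^{-1}x_0=-\sum_{t\ge1}d_t\lambda^{-t}.
$$
Each progression contributes to the right hand side an elementary fraction
$\pm\lambda^{b-a}/(\lambda^b-1)$. The numbers $x_0$ and $x_1-q/N_j$ are bounded
integers, and each of $1$ and $\lambda^{-1}$ is a sum of two elementary
fractions with $b=1$. This proves (c).

\medskip
For the implication (c)$\Rightarrow$(a) it is enough to construct mixed states,
in view of the following remark. An $\Ad U$-invariant state is a convex
combination of eigenvector states. Regard these combinations as probability
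measures on the compact space of functions $\Z^2\to\{|z|\le1\}$, and take a
weak limit point. We obtain that {\it a limit of invariant states is the
barycenter of a probability measure on the set of semiclassical measures}.

The states are provided by the next lemma. The sum mapping $g$ in it is not
assumed to be injective, unlike the one in \cite{N}, and for this reason we
apply Voiculescu's mapping to a Gaussian matrix.

\medskip\noindent
{\bf Lemma 3.} {\it Consider a quantization of level $N$ and a homomorphism
$g\colon\Z^k\to\Z^2$. Set $\Lambda=g^{-1}(N\Z^2)$. Let $W(z)\in\C u_{g(z)}$ be
unitaries such that $W(z)=1$ for $z\in\Lambda$ and
$$
W(z)W(z')=e^{i\Omega(z,z')}W(z+z'),
$$
where $\Omega$ is a real antisymmetric bilinear form on $\R^k$. Let $Q$ be a
scalar product on $\R^k$, $Q(z)=Q(z,z)$, such that
$\Omega(z,z')^2\le Q(z)Q(z')$. Let $w$ be a random element of $\Lambda$ with
probabilities proportional to $e^{-Q(w)}$. Then
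\begin{equation} \label{e6}
\E\,e^{2Q(\zeta,w)}\le e^{Q(\zeta)}\ \ \forall\zeta\in\R^k,
\end{equation}
and there exists a state $\rho$ such that, for all $z\in\Z^k$,
\begin{equation} \label{e7}
\rho(W(z))=e^{-Q(z)}\,\E\,e^{2Q(z,w)+i\Omega(z,w)},\qquad
|\rho(W(z))-1|\le40\,Q(z)^{1/2}.
\end{equation}}

\noindent{\it Proof.}
The inequality (\ref{e6}) says that
$\sum_{w\in\Lambda}e^{-Q(w-\zeta)}\le\sum_{w\in\Lambda}e^{-Q(w)}$. This is a
well-known consequence of the Poisson summation formula (cf.\ \cite{Ba}), since
the Fourier transform of a Gaussian is positive.

For $X=\{1,\ldots,n\}$, consider the unital completely positive mapping
$$
\Mat(X)^{\otimes k}=\Mat(X^k)\to\Mat_N(\C),\qquad
(a_{xy})\mapsto{1\over|X|^k}\sum_{x,y\in X^k}a_{xy}W(x)W(y)^*.
$$
By the assumption on $Q$, the kernel $2Q(x,y)+i\Omega(x,y)$ is positive
semidefinite. By Schur's theorem so is its exponential, and hence so is the
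matrix $a_{xy}=e^{-Q(x-y)+i\Omega(x,y)}$. The image of this matrix is
$|X|^{-k}\sum_{x,y}e^{-Q(x-y)}W(x-y)$. Letting $n\to\infty$, we conclude that
$$
\Theta=\sum_{z\in\Z^k}e^{-Q(z)}W(z)\ge0.
$$
The normalized trace $\tau$ of $W(z)$ is $1$ on $\Lambda$ and $0$ outside
$\Lambda$. So
$\tau(W(z)\Theta)=\sum_{w\in\Lambda}e^{-Q(w-z)+i\Omega(z,w)}$, and the state
$\rho=\tau(\,\cdot\,\Theta)/\tau(\Theta)$ satisfies the equality in (\ref{e7}).

To prove the last estimate we may assume that $\eta=Q(z)^{1/2}\in(0,1]$. Write
$\Omega(z,\cdot)=2Q(\zeta,\cdot)$; then $Q(\zeta)^{1/2}\le\eta/2$. For
$\xi=(|2Q(z,w)|+|2Q(\zeta,w)|)/\eta$, the inequality (\ref{e6}) applied to the
four vectors $(\pm z\pm\zeta)/\eta$ gives $\E\,e^\xi\le4e^{9/4}<39$. By
convexity,
$$
|\rho(W(z))-1|\le\eta^2+\E(e^{\eta\xi}-1)\le\eta+\eta\,\E\,e^\xi\le40\eta.
$$
\eop

Now assume (c). Passing to a subsequence, we may suppose that the number of
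terms in (\ref{e3}) is constant, and that each $b_i$ either is constant or
tends to infinity. After multiplication by the numbers $D_{b_i}$ corresponding
to the constant $b_i$, those terms become integers. So, changing $q$ and $r$,
we may assume that (\ref{e3}) holds with $b_i\to\infty$ for all $i$. Denote its
right hand side by $A(t)$. We will mostly omit the index $j$.

First we remove the scalars $u_{Nh}$. On the group
$\{h\in\Z^2:Nh\in2\Z^2\}$ the function $h\mapsto u_{Nh}$ is a $T$-invariant
character. It is trivial on $2(T-I)\Z^2\supset2D_1\Z^2$, so it equals
$e(\sigma(h,f)/2D_1)$ for some $f\in\Z^2$ bounded independently of $j$. The
unitaries
$$
\tilde u_g=e\Bigl(-{\sigma(g,f)\over2D_1N}\Bigr)u_g,\qquad g\in2\Z^2,
$$
multiply in the same way as the $u_g$ and depend only on $g$ mod $N$. Choose a
common multiple $p$ of the $b_i$ such that $T^p\equiv I$ mod $2D_1N$. Then
$u_{T^pg}=u_g$ for all $g\in\Z^2$, so $U^p$ is scalar. Set $v=(2D_1q,0)$ and
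$$
g(z)=\sum^{p-1}_{t=0}z_tT^tv,\qquad W(z)=\tilde u_{g(z)}\qquad(z\in\Z^p).
$$
We have $\sigma(v,Tv)=4qc_1$ with an integer $c_1$ independent of $j$. By
(\ref{e1}) and (\ref{e3}),
$$
{\sigma(T^sv,T^tv)\over2N}=c_1{q\ell_{t-s}-q\ell_{s-t}\over N}
 \equiv c_1(A(t-s)-A(s-t))\ \ {\rm mod}\ \Z,
$$
so we can take
$\Omega(z,z')=2\pi c_1\sum_{s,t}z_sz'_t(A(t-s)-A(s-t))$. Let
$z^{(i)}\in\R^{b_i}$ be the vector of the sums of $z_t$ over the residue
classes modulo $b_i$. By the second inequality in (\ref{e2}),
$$
\Bigl|\sum_{s,t}z_sz'_t\kappa_{b_i}(t-s+a_i)\Bigr|
 \le C||z^{(i)}||_2\,||z'^{(i)}||_2.
$$
Hence Lemma 3 applies to $Q(z)=K(||z||^2_2+\sum_i||z^{(i)}||^2_2)$ with a
constant $K$ independent of $j$. Let $\rho$ be the resulting state. Passing to
a subsequence, we may assume that the invariant states
$\phi_j=p^{-1}\sum^{p-1}_{t=0}\rho\circ\Ad U^t$ converge to a measure $\mu$.

Fix $L\in\N$ and an integral vector $z$ supported in $\{0,\ldots,L-1\}$. We
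have $e^{i\Omega(z',w)}=1$ for all $z'\in\Z^p$ and $w\in\Lambda$, because
$g(z')\in2\Z^2$ and $g(w)\in N\Z^2$. Both $Q$ and $\Lambda$ are invariant under
cyclic shifts of coordinates. So, by (\ref{e7}), $\rho(\tilde u_{T^tg(z)})$
does not depend on $t$. Since $g(z)\in2D_1q\Z^2$, the formulas (\ref{e1}) and
(\ref{e3}) give
$$
||\tilde u_{T^tg(z)}-u_{T^tg(z)}||=O(|A(t)|+|A(t-1)|).
$$
The mean of $|A(t)|$ is at most $C\sum_i1/b_i$, which tends to zero. Therefore
\begin{equation} \label{e8}
\int\chi_{g(z)}\,d\mu=\lim_{j\to\infty}e^{-Q(z)}\,\E\,e^{2Q(z,w)}.
\end{equation}
For large $j$ we have $Q(z)=K'||z||^2_2$, where $K'=K(r+1)$.

Let ${\bf1}_t$ be the basis vectors of $\Z^p$. We compare the function and the
random variable
$$
\psi_L={1\over L}\sum^{L-1}_{t=0}{\rm Re}\,\chi_{T^tv},\qquad
\xi_{Lj}={e^{-K'}\over L}\sum^{L-1}_{t=0}\cosh2Q({\bf1}_t,w)\ge e^{-K'}.
$$
Their $k$-th powers are the averages of $\chi_{g(z)}$ and of
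$e^{-kK'}e^{2Q(z,w)}$, respectively, over
$z=\pm{\bf1}_{t_1}\pm\ldots\pm{\bf1}_{t_k}$. If $t_1,\ldots,t_k$ are distinct,
then $Q(z)=kK'$. The other terms form a proportion $O(1/L)$, and by (\ref{e6})
their expectations are bounded in terms of $k$ and $K'$. So (\ref{e8}) implies
that, for any polynomial $R$,
$$
\limsup_{j\to\infty}\Bigl|\int R(\psi_L)\,d\mu-\E R(\xi_{Lj})\Bigr|=O(1/L).
$$
By Birkhoff's theorem, $\psi=\lim\psi_L$ exists $\mu$-almost everywhere, and
$|\psi|\le1$. Taking $R(x)=(x-e^{-K'})R_1(x)^2$, we obtain
$\int(\psi-e^{-K'})R_1(\psi)^2d\mu\ge0$ for all real polynomials $R_1$, and
hence for all real continuous functions $R_1$. Thus $\psi\ge e^{-K'}$ almost
everywhere for $\mu$. But $\psi_L\to0$ almost everywhere for $m$, so
$\mu\perp m$. Since $\mu$ is a barycenter of semiclassical measures, almost all
of these are singular too. This gives (a) and finishes the proof of Theorem 2.

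\bigskip

\section{Scars with long periods}
Here we prove Theorem 1(iii). As in \cite{FND}, the states will be localized
during one half of the period.

For large $n$, choose an integer $k=k_n\in[n^4,2n^4]$ in such a way that any
fixed natural number eventually divides $k_n$. Since $\ell_0=0$ and $(\ell_t)$
is periodic modulo any natural number, the same is then true of $\ell_{k_n}$.
Let ${\cal P}$ be the set of odd primes not exceeding $n$, and $\Pi$ their
product. Define $N=N_n$ and a polynomial $R$ by
$$
2N=\Bigl|\ell_k\prod_{a\in{\cal P}}{\ell_{ka}\over\ell_k}\Bigr|,\qquad
R(y)=(y-1)\prod_{a\in{\cal P}}{y^a-1\over y-1}.
$$
The degree $d$ of $R$ is odd and at most $n^2$, and
$2N=\pm\delta^{-1}\lambda^{-kd}R(\lambda^{2k})$. So $\log N=O(n^6)$. By
(\ref{e4}) and Chebyshev's estimate, $P(N)\ge\Pi\ge e^{cn}$ with $c>0$. Hence
$P(N)\ge\exp((\log N)^{1/7})$ for large $n$. The number $N$ is even for large
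$n$, and we take the quantization with $u_g=1$ on $N\Z^2$.

The roots $\zeta$ of $R$ are simple, satisfy $\zeta^\Pi=1$, and lie at distance
at least $n^{-2}$ from each other. So the polynomial
$$
R_1(y)={y^\Pi-1\over R(y)}=\sum_\zeta{1\over R'(\zeta)}\,{y^\Pi-1\over y-\zeta}
$$
has integral coefficients of modulus at most $dn^{2d}$. With $p=2k\Pi$ we have
$$
{1\over2N}=\pm{(\lambda-\lambda^{-1})\lambda^{kd}R_1(\lambda^{2k})\over\lambda^p-1}.
$$
This is a sum of $e^{O(n^2\log n)}$ elementary fractions with $b=p$ and, since
$d$ is odd, with $a\equiv k\pm1$ mod $2k$. Apply (\ref{e3}) with $2N$ in place
of $N$. We get $T^p\equiv I$ mod $2N$, so that $U^p$ is scalar, and by
(\ref{e2})
\begin{equation} \label{e9}
\dist(\ell_t/2N,\Z)\le e^{O(n^2\log n)}|\lambda|^{-\dist(t,k+2k\Z)}.
\end{equation}

Let $J$ be the set of $t\in\{0,\ldots,p-1\}$ whose residue modulo $2k$ lies in
$[0,k-n^3]$. Then $|J|/p\to1/2$, and $\dist(t-s,k+2k\Z)\ge n^3$ for $s,t\in J$.
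Set
$$
g(z)=\sum_{t\in J}T^tz_t,\qquad W(z)=u_{g(z)}\qquad(z\in(\Z^2)^J).
$$
If $z$ and $z'$ are standard basis vectors, then by (\ref{e1}) and (\ref{e9})
the number $\sigma(g(z),g(z'))/2N$ differs from the nearest integer by at most
$e^{-c'n^3}$, $c'>0$. These differences, multiplied by $2\pi$, define an
antisymmetric form $\Omega$ as in Lemma 3. Since $p=e^{O(n\log n)}$, its norm
is less than $1/n$ for large $n$. So we may take $Q(z)=||z||^2_2/n$. By
(\ref{e7}) we obtain states $\rho$ such that, for each $h\in\Z^2$,
$\rho(u_{T^th})\to1$ uniformly in $t\in J$.

Let $x\in\Q^2$, and let $\nu$ be the uniform measure on its orbit in $\T^2$.
For large $n$ we have $Nx\in\Z^2$, and the state
$\rho_x=\rho(u^*_{Nx}\,\cdot\,u_{Nx})$ satisfies
$\rho_x(u_{T^th})=\chi_h(T^{-t}x)\rho(u_{T^th})$. The set $J$ consists of
intervals whose lengths tend to infinity, so the averages of
$\rho_x\circ\Ad U^t$ over $t\in J$ converge to $\nu$. The averages over the
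whole period are invariant states, and any of their limits $\mu$ satisfies
$\mu\ge{1\over2}\nu$.

The measure $\mu$ is a barycenter of semiclassical measures, which by
Theorem 1(i) are of the form ${1\over2}(m+\nu')$. Since $\nu\perp m$, the
barycenter of the $\nu'$ dominates $\nu$, and so equals $\nu$. As $\nu$ is
ergodic, almost all the $\nu'$ coincide with it. Thus ${1\over2}(m+\nu)$ is a
semiclassical measure. All periodic points of $T$ are rational, and the
measures on periodic orbits are dense in the set of invariant probability
measures \cite{Si}. Since the set of semiclassical measures is closed,
Theorem 1(iii) follows.

\bigskip

\begin{thebibliography}{FND}

\bibitem[AN]{AN} N. Anantharaman, S. Nonnenmacher, {\it Entropy of
semiclassical measures of the Walsh-quantized baker's map}, Ann. Henri
Poincar\'e {\bf 8} (2007), 37--74.

\bibitem[Ba]{Ba} W. Banaszczyk, {\it New bounds in some transference theorems
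in the geometry of numbers}, Math. Ann. {\bf 296} (1993), 625--635.

\bibitem[Bo]{Bo} J. Bourgain, {\it A remark on quantum ergodicity for CAT
maps}, in: Geometric Aspects of Functional Analysis, Lecture Notes in Math.
{\bf 1910}, Springer, 2007, 89--98.

\bibitem[BD]{BD} A. Bouzouina, S. De Bi\`evre, {\it Equipartition of the
eigenfunctions of quantized ergodic maps on the torus}, Commun. Math. Phys.
{\bf 178} (1996), 83--105.

\bibitem[Br]{Br} S. Brooks, {\it On the entropy of quantum limits for
2-dimensional cat maps}, Commun. Math. Phys. {\bf 293} (2010), 231--255.

\bibitem[D]{D} S. Dyatlov, {\it Macroscopic limits of chaotic eigenfunctions},
Proc. Int. Cong. Math. 2022, Vol.~5, 3704--3723.

\bibitem[DJ]{DJ} S. Dyatlov, M. J\'ez\'equel, {\it Semiclassical measures for
higher dimensional quantum cat maps}, Ann. Henri Poincar\'e {\bf 25} (2024),
1545--1605.

\bibitem[FN]{FN} F. Faure, S. Nonnenmacher, {\it On the maximal scarring for
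quantum cat map eigenstates}, Commun. Math. Phys. {\bf 245} (2004), 201--214.

\bibitem[FND]{FND} F. Faure, S. Nonnenmacher, S. De Bi\`evre, {\it Scarred
eigenstates for quantum cat maps of minimal periods}, Commun. Math. Phys.
{\bf 239} (2003), 449--492.

\bibitem[GS]{GS} B. Green, T. Sanders, {\it A quantitative version of the
idempotent theorem in harmonic analysis}, Ann. of Math. {\bf 168} (2008),
1025--1054.

\bibitem[HB]{HB} J.H. Hannay, M.V. Berry, {\it Quantization of linear maps on a
torus -- Fresnel diffraction by a periodic grating}, Physica D {\bf 1} (1980),
267--290.

\bibitem[HL]{HL} H. Helson, D. Lowdenslager, {\it Prediction theory and Fourier
series in several variables}, Acta Math. {\bf 99} (1958), 165--202.

\bibitem[Ko]{Ko} R. Koirala, {\it Equidistribution of eigenfunctions of quantum
cat maps}, arXiv:2605.06569.

\bibitem[KR]{KR} P. Kurlberg, Z. Rudnick, {\it On quantum ergodicity for linear
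maps of the torus}, Commun. Math. Phys. {\bf 222} (2001), 201--227.

\bibitem[Nar]{Nar} H. Narnhofer, {\it Quantized Arnold cat maps can be entropic
K systems}, J. Math. Phys. {\bf 33} (1992), 1502--1510.

\bibitem[NT]{NT} H. Narnhofer, W. Thirring, {\it C$^*$-dynamical systems that
are asymptotically highly anticommutative}, Lett. Math. Phys. {\bf 35} (1995),
145--154.

\bibitem[N]{N} S.V. Neshveyev, {\it On the K-property of quantized Arnold cat
maps}, J. Math. Phys. {\bf 41} (2000), 1961--1965.

\bibitem[Ri]{Ri} G. Rivi\`ere, {\it Entropy of quantum limits for symplectic
linear maps of the multidimensional torus}, arXiv:1003.5061.

\bibitem[Sc]{Sc} N. Schwartz, {\it The full delocalization of eigenstates for
the quantized cat map}, arXiv:2103.06633.

\bibitem[Si]{Si} K. Sigmund, {\it Generic properties of invariant measures for
Axiom A diffeomorphisms}, Invent. Math. {\bf 11} (1970), 99--109.

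\bibitem[V]{V} D. Voiculescu, {\it Dynamical approximation entropies and
topological entropy in operator algebras}, Commun. Math. Phys. {\bf 170}
(1995), 249--281.

\end{thebibliography}

\end{document}
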